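\documentclass[12pt,onecolumn]{IEEEtran}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{remark}
\newtheorem{thm}{Theorem}
\newtheorem{defn}{Definition}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newtheorem{cor}{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\ket}[1]{\left|#1\right\rangle}
\newcommand{\CNOT}{\mathrm{CNOT}}
\newcommand{\CZ}{\mathrm{CZ}}
\newcommand{\CCZ}{\mathrm{CCZ}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Constant-Space Quantum Fault Tolerance\\ with Polyloglog Time Overhead}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The best known threshold theorems with constant space overhead slow a quantum
computation by a factor logarithmic in its size. Nguyen and Pattison have
conjectured that this is optimal up to sub-polylogarithmic factors. It is
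shown that the conjecture is false. Every Clifford+$\CCZ$ circuit of width
$W$ and depth $D$, with arbitrary connectivity, can be simulated to error
$\varepsilon$ under local stochastic noise of constant rate using $O(W)$
qubits and depth $D\,(\log\log(WD/\varepsilon))^{O(1)}$. The circuit is
required to have width at least $\exp((\log\log(WD/\varepsilon))^{c})$ for a
constant $c$. As in the earlier theorems, classical control is noiseless and
its running time is counted. The main step is an entanglement purification
protocol for arbitrary sparse networks. It tolerates $t$ faulty Bell pairs
while consuming only $\polylog t$ pairs per output, even when no two outputs
join the same two sites.
\end{abstract}

\section{Introduction}

\IEEEPARstart{V}{on} Neumann \cite{vonNeumann} showed that unreliable gates
can compute reliably at the price of a logarithmic factor in size. The
threshold theorem \cite{AB,KLZ} gives a quantum counterpart, with
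polylogarithmic overhead in both space and time. How far these overheads can
be lowered is a basic question about the cost of quantum computing.

Gottesman \cite{GottesmanConstant} and Fawzi \emph{et al.} \cite{FGL} made the
space overhead constant, with a polynomial overhead in time. The time overhead
was brought down to quasi-polylogarithmic by Yamasaki and Koashi \cite{YK} and
to polylogarithmic by Tamiya \emph{et al.} \cite{TKY}. For a circuit of size
$N$, Nguyen and Pattison \cite{NP} reached $\log^{1+o(1)}N$, and Han and Liu
\cite{HL} recently reached $O(\log N)$. Nguyen and Pattison traced their
remaining logarithm to the arbitrary connectivity of the simulated circuit, and
conjectured that it is optimal up to sub-polylogarithmic factors.

There is a natural reason to expect such a barrier. Among $N$ locations that
fail independently at a constant rate, runs of $\Omega(\log N)$ consecutive
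faults are to be expected. Every cut that a logical qubit crosses should
therefore contain $\Omega(\log N)$ physical wires. If these wires join two code
blocks, their cost can be shared only among the logical qubits that the two
blocks exchange. In a generic circuit, two small blocks typically exchange at
most one.

This paper shows that every cut can be made wide while every connection stays
thin. We add connections along products of the permutations that we wish to
implement, so that each connection lies on many short cycles. Parity checks
around these cycles are arranged in levels. Each level doubles the number of
faults needed to hide an error, but enlarges the checks by only a factor
$1+o(1)$. After $O(\log\log N)$ levels, every cut is wide enough. The result is
a threshold theorem with constant space overhead and time overhead
$(\log\log N)^{O(1)}$, which disproves the conjecture.

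Sections \ref{sec:model} and \ref{sec:noise} describe the circuit and noise
models. Section \ref{sec:lemmas} adapts three known tools to our needs. The
main new ingredient, the purification protocol, is given in Section
\ref{sec:key}. In Section \ref{sec:sparse} it is used to compute in the
presence of locally sparse faults, and in Section \ref{sec:general} we prove
the threshold theorem. Consequences are drawn in Section
\ref{sec:consequences}.

\emph{Notation:} Logarithms are to base $2$, and $[K]=\{1,\ldots,K\}$. The
expressions $\poly(x)$ and $\polylog x$ denote quantities bounded by a fixed
polynomial in $x$ and in $\log x$, respectively. For a subspace
$C\subseteq\F_2^\nu$, the \emph{CSS state} $\ket{C}$ is the uniform
superposition over $C$. Normalizing constants are omitted.

\section{Circuit Model}\label{sec:model}

\subsection{Description of Model}

\begin{itemize}
\item A circuit runs in steps. A step consists of one layer of quantum
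operations on disjoint sets of qubits, and one layer of noiseless classical
gates of bounded fan-in and fan-out. There is no geometric constraint.

\item The \emph{width} of a circuit is the largest number of qubits in use at
one time. Its \emph{depth} is the number of steps.

\item The circuit to be simulated is called the \emph{source circuit}. It
starts with all qubits in $\ket0$. Its operations are $H$, $S$, $\CNOT$,
$\CCZ$, an $X$ gate controlled by a classical bit, and a $Z$ measurement
followed by a reset. Its output is classical.

\item A \emph{physical circuit} uses preparation of $\ket0$, destructive $Z$
measurement, the Pauli gates, $H$, $S$, $T$ and $\CNOT$. The positions of all
operations are fixed in advance, but a gate may be switched on or off by a
classical bit.

\item A \emph{location} is a quantum operation of a physical circuit. Gates
that are switched off are locations, and so is each step in which a qubit waits.
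\end{itemize}

\subsection{Discussion of Model}

Up to the choice of a finite gate set, this is the model of \cite{NP,HL}.
Classical computation is noiseless but takes time, and qubits suffer noise
while they wait for it.

Other classically controlled gates can be added to the source circuit at
constant cost. One writes the control bit into a qubit, conditionally swaps the
operands with spare qubits, applies the gate to the spares, and swaps back. A
conditional swap is a constant-size circuit of $H$, $\CNOT$ and $\CCZ$ gates.

\section{Noise Model}\label{sec:noise}

A faulty location applies an arbitrary operation to its qubits and to an
environment shared by all faults. A faulty measurement is such an operation
followed by a correct measurement. Discarded qubits join the environment.

\begin{defn}
A random set $F$ is \emph{local stochastic with rate $p$} if
$\Pr(F'\subseteq F)\le p^{|F'|}$ for every set $F'$. The noise has rate $p$ if
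the set of faulty locations has this property.
\end{defn}

For any set $\mathcal R$ of locations, a union bound gives
\begin{equation}\label{eq:union}
\Pr\left(|F\cap\mathcal R|\ge f\right)\le\binom{|\mathcal R|}{f}p^{f}.
\end{equation}

\begin{defn}
Let $\mathcal E$ be a set of Pauli operators. A state is \emph{$\ket\Psi$ with
errors in $\mathcal E$} if, together with the environment, it has the form
$\sum_{E\in\mathcal E}E\ket\Psi\otimes\ket{\chi_E}$.
\end{defn}

We use two standard principles. First, these states form a linear space. Once
the fault set and the measurement record are fixed, the circuit acts linearly,
and each fault can be expanded in Pauli operators. To show that such a form is
maintained, it is therefore enough to treat one Pauli error on the input and
Pauli faults at the faulty locations.

Second, suppose that $\ket\Psi$ is an encoded state and that $\mathcal E$ is
correctable. If some blocks are measured and the outcomes are decoded, then the
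logical outcomes have the same distribution as for $\ket\Psi$. This follows
from the Knill--Laflamme conditions \cite{KL}.

\section{Definitions and Main Lemmas}\label{sec:lemmas}

Throughout, $t\ge2$ is a power of two. It is the number of faults that we
tolerate in any one neighborhood.

\subsection{A Code with Transversal Gates}

We use a quantum Reed--Solomon code, as in \cite{AB,KT,NP}. Let $k=16t$. Let
$q=2^s$, where $s$ is the least odd integer with $q\ge16k$. Choose
$\F_2$-subspaces $A\subset A'\subset\F_q$ of sizes $k$ and $8k$, and a coset
$B\ne A'$ of $A'$. Encode $x\in\F_2^A$ as
\[
\ket{\bar x}=\sum_{\deg f<2k,\ f|_A=x}\ket{f|_B},\qquad f\in\F_q[\xi].
\]
A \emph{block} thus holds $k$ logical qubits in $8k$ \emph{symbols} of $s$
qubits each. A symbol on which an error acts is called \emph{bad}.

\begin{lem}\label{lem:code}
This CSS code has the following properties.
\begin{enumerate}
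\item[(a)] It is encoded in place by a $\CNOT$ circuit of depth $\polylog t$,
with ancillas in $\ket0$ and $\ket+$.
\item[(b)] Errors on $8t$ symbols are correctable. If a block with at most $8t$
bad symbols is measured in the $Z$ or the $X$ basis, then the logical outcomes
are recovered by a classical circuit of size $\poly(t)$ and depth $\polylog t$.
\item[(c)] Each of $S$, $\CNOT$, $\CZ$ and $\CCZ$ can be applied to all $k$
logical qubits of one, two or three blocks by a circuit of depth $\polylog t$
that acts separately on each position $\beta\in B$.
\end{enumerate}
\end{lem}

\begin{IEEEproof}
(a) We use the additive Fourier transform of \cite{LCH}. Take a maximal chain
$A_0\subset A_1\subset\cdots$ of subspaces that passes through $A$ and ends at
$A'$. Put $w_j=\prod_{a\in A_j}(\xi+a)$. This polynomial is additive, so it is
constant on each coset of $A_j$ and takes distinct values on distinct cosets.
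The products $\prod_jw_j^{i_j}$ with $i_j\in\{0,1\}$ have degrees
$0,\ldots,8k-1$, and we use them as a basis. Those of degree at least $k$
vanish on $A$.

Write a polynomial of degree less than $2^{j+1}$ as $f_0+w_jf_1$, with $f_0$
and $f_1$ of degree less than $2^j$. One layer of invertible $2\times2$ maps
reduces its evaluation on a coset of $A_{j+1}$ to two evaluations on cosets of
$A_j$. Each such map is a $\CNOT$ circuit of size $O(s^2)$. To encode, apply
the inverse transform on $A$ to obtain the first $k$ coefficients. Put the next
$k$ in uniform superposition, set the rest to zero, and apply the transform on
$B$.

(b) A $Z$ measurement returns a word of a Reed--Solomon code of distance
$6k+1$. Under the trace pairing, an $X$ measurement returns a word of the dual
of $\{f|_B:\deg f<2k,\ f|_A=0\}$. This dual is a generalized Reed--Solomon code
of distance $k+1$. Both codes correct $k/2=8t$ errors, and the logical outcomes
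are linear functions of the corrected word. Berlekamp--Welch decoding amounts
to solving linear systems, which can be done in polynomial size and
polylogarithmic depth \cite{BGH,Mulmuley}.

(c) The gate $\CNOT$ is transversal in every CSS code. By interpolation, there
are $c_\beta\in\F_q$ such that
$\sum_{a\in A}f(a)=\sum_{\beta\in B}c_\beta f(\beta)$ whenever $\deg f<8k$.
Since $s$ is odd, $\Tr(x)=x$ for $x\in\F_2$. Hence the phases
$(-1)^{\Tr(c_\beta xy)}$ and $(-1)^{\Tr(c_\beta xyz)}$ at position $\beta$
implement $\CZ$ and $\CCZ$.

For $S$, let $G_\beta$ be the $0/1$ Gram matrix of the form $\Tr(c_\beta xy)$,
and put $Q_\beta(x)=x^{\mathsf T}G_\beta x\bmod4$. Then
$Q_\beta(x+y)=Q_\beta(x)+Q_\beta(y)+2\Tr(c_\beta xy)$. It follows that
\[
f\longmapsto\sum_{\beta\in B}Q_\beta(f(\beta))-\left|\{a\in A:f(a)=1\}\right|
\pmod 4
\]
is additive on the polynomials with $\deg f<2k$ and $f(A)\subseteq\F_2$. It is
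therefore twice an $\F_2$-linear function of $f|_B$, which $Z$ gates can
cancel. The phases $i^{Q_\beta}$, followed by these $Z$ gates, implement $S$.
All the symbol operations above have circuits of size $\poly(s)$.
\end{IEEEproof}

\subsection{Preparing Identical States}

Many copies of one CSS state can be checked against each other with a classical
code \cite{LZB,ZLB,NP}. We need a version whose residual error does not depend
on the state. Put $\mu=2\log(2t)$ and $L=t\binom{\mu}{\mu/2}\le4t^3$.

\begin{lem}\label{lem:factory}
Suppose that a circuit of width $\nu'$ and depth $D_0$ prepares a CSS state
$\ket C$ on $\nu$ qubits. Then there is a circuit, called a \emph{factory}, of
width $O(L\nu'\log t)$ and depth $D_0+O(\log\nu)+\polylog t$, that prepares $L$
copies of $\ket C$. If the factory has $f\le t$ faults, then each copy has
errors on at most $f$ qubits.
\end{lem}

\begin{IEEEproof}
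A \emph{batch} consists of $2^\mu$ copies, indexed by the subsets
$r\subseteq[\mu]$. View them as the rows of an array with $\nu$ columns. To
each column apply the $\CNOT$ circuit of depth $\mu$ that maps $(x_r)$ to
$(\sum_{r'\supseteq r}x_{r'})$. This leaves $\ket C^{\otimes2^\mu}$ unchanged.
Measure the rows with $|r|<\mu/2$ in the $Z$ basis, and those with $|r|>\mu/2$
in the $X$ basis. Accept the batch if the former outcomes all lie in $C$ and
the latter all lie in $C^\perp$.

Run $2t$ batches. Bring the accepted ones to the front with a sorting network
\cite{Batcher} of classically controlled swaps, and output the unmeasured rows
of the first $t$. A batch without faults is accepted, so only accepted batches
are output. The resource bounds follow from
$2^\mu\le(\mu+1)\binom{\mu}{\mu/2}$.

The Pauli images of $\ket C$ span all states on $\nu$ qubits. We may therefore
assume that row $r$ of a batch is prepared with an error $X^{a_r}Z^{b_r}$,
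which is trivial for all but $t$ rows. Every later fault lies in one column,
and no later gate mixes columns. Let $I$ be the set of columns that contain
such a fault, so that $|I|\le f$. Outside $I$, row $r$ ends with $X$ error
$\sum_{r'\supseteq r}a_{r'}$ and $Z$ error $\sum_{r'\subseteq r}b_{r'}$. In an
accepted batch, then,
\[
\sum_{r'\supseteq r}a_{r'}\in C+\F_2^I\qquad\text{whenever }|r|<\mu/2.
\]
The coefficients of these sums form a parity-check matrix of the Reed--Muller
code of order $\mu/2$, whose distance is $2^{\mu/2}=2t$. Any $t$ columns of
this matrix are independent, so every $a_r$ lies in $C+\F_2^I$. Complementing
the subsets shows in the same way that every $b_r$ lies in $C^\perp+\F_2^I$. Up
to stabilizers of $\ket C$, all output errors are thus confined to $I$.
\end{IEEEproof}

\subsection{Lowering the Noise Rate}

The next lemma is the usual level reduction for concatenated codes, together
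with a decoding interface; see also \cite{NP,HK}. A circuit \emph{releases} a
qubit when it hands that qubit to a surrounding circuit.

\begin{lem}\label{lem:reduction}
There are constants $p_1,c_1>0$ with the following property. Let
$0<\eta\le1/4$, and let $\mathcal C$ be a physical circuit that may release
qubits and exchange classical bits with its surroundings. Then there is a
physical circuit $\mathcal C'$, whose width and depth are larger by a factor
$\polylog(1/\eta)$, such that $\mathcal C'$ under noise of rate $p\le p_1$ is
equivalent to $\mathcal C$ under noise of rate $\eta$, with additional faults
on the released qubits. The set of released qubits that suffer an additional
fault is local stochastic with rate $c_1p$.
\end{lem}

\begin{IEEEproof}
See the Appendix.
\end{IEEEproof}

Taking $\eta=2^{-\polylog t}$ costs only a factor $\polylog t$. We can
therefore afford neighborhoods of size $2^{\polylog t}$.

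\section{Key Result: Purification along Arbitrary Permutations}\label{sec:key}

Let $P$ be a finite set of \emph{sites}. A \emph{family of pairs along a
permutation $g$} of $P$ consists of one Bell pair for each $v\in P$, with its
\emph{tail} qubit at $v$ and its \emph{head} qubit at $g(v)$. Each site holds
one tail and one head of the family. A pair has \emph{$X$ error $a$} and
\emph{$Z$ error $b$} if $ZZ$ and $XX$ take the values $(-1)^a$ and $(-1)^b$ on
it. A \emph{site circuit} prepares ancillas in $\ket0$ and $\ket+$, applies
$\CNOT$ gates, and finally measures some qubits in the $X$ or $Z$ basis. In
this section site circuits are noiseless.

\begin{thm}\label{thm:purify}
For every integer $\theta\ge2$ there are a power of two $K$, with
$\theta\le K\le2^{\polylog\theta}$, and a site circuit $\Gamma$ of width
$K\polylog\theta$ and depth $\polylog\theta$, for which the following holds.

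Given any $P$ and any permutations $g_1,\ldots,g_K$ of $P$, one can choose
$K\polylog\theta$ families of raw pairs such that applying $\Gamma$ at every
site leaves one family of output pairs along each $g_i$. Each output pair $w$
has a set $N(w)$ of at most $2^{\polylog\theta}$ raw pairs. If at most $\theta$
pairs in $N(w)$ have a Pauli error, then $w$ has no error after a Pauli
correction. The corrections are computed from the measurement outcomes in depth
$\polylog\theta$, with $2^{\polylog\theta}$ gates per output pair.
\end{thm}

\begin{rem}
Purification between two parties \cite{BDSW} needs more than $\theta$ pairs
between them to tolerate $\theta$ errors. Here two sites typically share only
$\polylog\theta$ pairs, and the protection comes from cycles. Protecting an
edge by short cycles through it is a familiar idea in distributed computing
\cite{PY}. The difficulty is to let many edges share their cycles without
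paying a constant factor each time the protection is doubled. Our distance
bound and decoder follow the tree arguments of Tanner \cite{Tanner}.
\end{rem}

\subsection{Links and Faces}

Fix an integer $J\ge2$, the number of levels. Let $\Delta$ be the least power
of two with $\Delta\ge J+3$, and put $d=\Delta-1$ and $R=2dJ$.

For every prime power $\Delta$ and odd $\kappa\ge3$, Lazebnik and Ustimenko
\cite{LU} construct a $\Delta$-regular bipartite graph with $\Delta^\kappa$
vertices on each side and girth at least $\kappa+5$. Let $\mathcal B$ be this
graph for $\kappa=2R+1$, and put $K_J=\Delta^\kappa=2^{\poly(J)}$. Split its
edges into $\Delta$ perfect matchings, and use one of them to label both sides
by $[K_J]$. The right vertex $i$ then has neighbors
$n_0(i)=i,n_1(i),\ldots,n_d(i)$, where each $n_r$ is a permutation. Let $\F$ be
the field of order $\Delta K_J$, and assign distinct elements of $\F$ to the
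edges of $\mathcal B$.

Given permutations $g_i$ of $P$ for $i\in[K_J]$, define
\[
g_{0,i}=g_i,\qquad
g_{\tau+1,i}=g_{\tau,n_d(i)}\circ\cdots\circ g_{\tau,n_1(i)}
\quad(0\le\tau<R).
\]

\begin{defn}
For $0\le\tau\le R$, the \emph{link} $(\tau,i,v)$ has tail $v$, head
$g_{\tau,i}(v)$ and \emph{layer} $\tau$. For $0\le\tau<R$, the \emph{face}
$(\tau,i,v)$ has \emph{corners} $v_0=v$ and $v_r=g_{\tau,n_r(i)}(v_{r-1})$ for
$r\in[d]$. Its $r$th \emph{side} is the link $(\tau,n_r(i),v_{r-1})$, which
runs from $v_{r-1}$ to $v_r$. Its \emph{chord} is the link $(\tau+1,i,v)$,
which runs from $v_0$ to $v_d$.
\end{defn}

Let $\mathcal G$ be the bipartite graph that joins each face to its $r$th side
by an edge of color $r$, and to its chord by an edge of color $0$. A link of
layer less than $R$ has exactly one edge of each color $r\in[d]$. A link of
positive layer has exactly one edge of color $0$.

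Forgetting $\tau$ and $v$ maps $\mathcal G$ to $\mathcal B$, and this map is
injective on the edges at each vertex. Hence $\mathcal G$ has girth greater
than $2R$, whatever the permutations are. An edge $\iota$ of $\mathcal G$
inherits an element $\alpha_\iota\in\F$ from $\mathcal B$. These elements are
distinct along any path of length at most $R$.

For a link $w$ of layer $0$, let $\mathcal T_w$ consist of the edges with an
endpoint at distance less than $R$ from $w$. This is a tree of depth $R$,
rooted at $w$. Vertices at distance less than $R$ are called \emph{interior}.
No interior link has layer $R$.

\subsection{A Code on the Incidence Graph}

Put $m_0=1$ and $m_{j+1}=\lceil(d+1)m_j/(d-2)\rceil$. Since $d-2\ge J$,
induction gives
\begin{equation}\label{eq:growth}
m_j\le(j+1)\left(1+\frac3{d-2}\right)^{j}\le e^3(J+1)\qquad(j\le J).
\end{equation}
Consider polynomials in $\xi$ with coefficients in $\F^{m_j}$. Let $U_j$ be the
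space of those of degree less than $d$, and $V_{j+1}$ the space of those of
degree at most $d$. Put $V_0=\F_2$. The space $V_j$ embeds in
$(\F^{m_j})^{d-2}$. A $[d,d-2,3]$ Reed--Solomon code therefore gives
$\F_2$-linear maps
\[
c^j_1,\ldots,c^j_d:V_j\to\F^{m_j},
\]
at least three of which are nonzero on each nonzero element of $V_j$. By
(\ref{eq:growth}), the elements of all these spaces have $\poly(J)$ bits.

A \emph{labeling} gives each edge $\iota$ of $\mathcal G$ a label
$z_\iota=(z^0_\iota,\ldots,z^{J-1}_\iota)$ with $z^j_\iota\in U_j$. It also
gives each link $u$ of layer $0$ a bit $e^0_u$. Put $e^0_u=0$ for the other
links, and define
\begin{equation}\label{eq:hash}
e^{j+1}_u=\sum_{\iota\ni u}(\xi+\alpha_\iota)\,z^j_\iota\ \in V_{j+1}.
\end{equation}
The \emph{checks} are the following linear expressions, for $0\le j<J$:
\begin{align}
&\sum_{\iota\ni\varphi}z^j_\iota
&&\text{for each face }\varphi,\label{eq:face}\\
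&[\xi^{r-1}]\,z^j_\iota+c^j_r(e^j_u)
&&\text{for each link $u$ and its edge $\iota$ of color $r\in[d]$}.
\label{eq:link}
\end{align}
Here $[\xi^{r-1}]$ extracts a coefficient.

\begin{lem}\label{lem:distance}
Let $w$ be a link of layer $0$. If all checks at interior vertices of
$\mathcal T_w$ vanish and $e^0_w=1$, then more than $2^J$ edges of
$\mathcal T_w$ have a nonzero label.
\end{lem}

\begin{IEEEproof}
Direct the tree away from $w$, and let the depth of an edge be that of its
lower end. We claim the following. Suppose that $z^j_\iota\ne0$, where
$j\le J-2$ and $\iota$ has depth at most $R-2d$. Then two edges below $\iota$
leave a common vertex, are at most $2d$ deeper than $\iota$, and are nonzero at
level $j$ or $j+1$.

To prove the claim, walk down from $\iota$ along edges that are nonzero at
level $j$. At a face, (\ref{eq:face}) shows that some outgoing edge is nonzero.
If two are, we are done. Otherwise the label passes through unchanged.

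At a link $u$ with $e^{j+1}_u\ne0$, (\ref{eq:link}) shows that three edges at
$u$ are nonzero at level $j+1$. Two of them are outgoing, and we are done. At a
link with $e^{j+1}_u=0$, (\ref{eq:hash}) shows that some outgoing edge is
nonzero at level $j$. If two are, we are done. Otherwise the incoming label $z$
and the outgoing label $z'$ satisfy $(\xi+\alpha)z=(\xi+\alpha')z'$, where
$\alpha$ and $\alpha'$ belong to the two edges.

Suppose that the walk passes $d$ links without finishing. Its last label $z''$
then satisfies
\[
z^j_\iota\prod_{h=1}^d(\xi+\alpha_h)=z''\prod_{h=1}^d(\xi+\alpha'_h),
\]
and the $2d$ field elements here are distinct. So $z^j_\iota$ vanishes at
$\alpha'_1,\ldots,\alpha'_d$. This is impossible, because $z^j_\iota$ is
nonzero and has degree less than $d$. The claim follows.

By (\ref{eq:link}), three edges at $w$ are nonzero at level $0$. Apply the
claim $J-1$ times, each time replacing every current edge by two edges below
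it. The levels stay below $J$, and the depths never exceed $1+2d(J-1)<R$. The
current edges always head disjoint subtrees. We end with $3\cdot2^{J-1}$
distinct edges with nonzero labels.
\end{IEEEproof}

The next lemma is what allows the checks to be measured without destroying the
output pairs.

\begin{lem}\label{lem:extension}
For each link $w$ of layer $0$ there is a labeling $\sigma_w$ such that all
checks vanish, $e^0_u=1$ exactly when $u=w$, the edges at any one face all have
the same label, and only edges of $\mathcal T_w$ have nonzero labels.
\end{lem}

\begin{IEEEproof}
Define the labels level by level. If a face has sides $u_1,\ldots,u_d$, give
each of its edges the level-$j$ label $\sum_{r=1}^dc^j_r(e^j_{u_r})\,\xi^{r-1}$.
Then (\ref{eq:link}) vanishes by construction. The sum (\ref{eq:face}) vanishes
because a face has $\Delta$ edges and $\Delta$ is even. By induction, $e^j$ is
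supported within distance $2j$ of $w$. Every face with a nonzero label is thus
within distance $2J-1<R$ of $w$.
\end{IEEEproof}

\subsection{Removing One Type of Error}

\begin{lem}\label{lem:onesided}
There is a site circuit of width $K_J\poly(J)$ and depth $\poly(J)$ that turns
$K_J\poly(J)$ families of raw pairs into families along any $K_J$ given
permutations. Each output pair $w$ has a set $N_J(w)$ of at most $2^{\poly(J)}$
raw pairs, and each raw pair lies in at most $M_J=\Delta^{R+1}$ of these sets.
After a Pauli correction,
\begin{enumerate}
\item[(a)] $w$ has no $X$ error if at most $2^{J-1}$ pairs in $N_J(w)$ have an
$X$ error;
\item[(b)] the $Z$ error of $w$ is a sum of $Z$ errors of pairs in $N_J(w)$.
\end{enumerate}
The corrections are computed in depth $\poly(J)$, with $2^{\poly(J)}$ gates per
output pair.
\end{lem}

\begin{IEEEproof}
Use one raw pair for each bit of a labeling. The bit $e^0_u$ gets a pair along
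the link $u$, and these pairs will be the outputs. Each bit of $z_\iota$ gets
an \emph{auxiliary} pair along the link at which $\iota$ ends. Pairs that
differ only in the site $v$ form a family along some $g_{\tau,i}$, so there are
$K_J\poly(J)$ families. The $X$ errors of the raw pairs form a labeling $a$,
and the $Z$ errors form a labeling $b$. Let $N_J(w)$ consist of $w$ and the
pairs on the edges of $\mathcal T_w$.

Using ancillas, each site measures the following parities in the $Z$ basis.
\begin{itemize}
\item At each corner of a face, two of the face's links meet. The corresponding
two edges of $\mathcal G$ each have a register of qubits there. Measure the
bitwise sum of these two registers.
\item At the tail of each link $u$, measure the expressions (\ref{eq:link}) for
$u$, evaluated on the tail qubits. At the head of $u$, measure them on the head
qubits.
\end{itemize}
Then all auxiliary qubits are measured in the $X$ basis.

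Every site is the $r$th corner of exactly one face with given $(\tau,i)$. It is
also the tail of exactly one link, and the head of exactly one link, with given
$(\tau,i)$. Hence the site circuit depends neither on the site nor on the
permutations. Each parity involves $\poly(J)$ qubits, and each qubit occurs in
$\poly(J)$ parities. The depth is therefore $\poly(J)$.

The $Z$ values of the tail and head of a pair add up to its $X$ error. So the
corner outcomes of a face add up to (\ref{eq:face}) evaluated on $a$. Likewise,
the outcomes at the two ends of a link add up to (\ref{eq:link}) evaluated on
$a$. We thus learn the values of all checks on $a$.

To correct $w$, consider the labelings of $\mathcal T_w$ that have these values
at the interior vertices. Find one, $\hat a$, with the fewest nonzero edge
labels, and apply $X$ to the head of $w$ if its bit $e^0_w$ is $1$. Under the
hypothesis of (a), both $a$ and $\hat a$ have at most $2^{J-1}$ nonzero edge
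labels on $\mathcal T_w$. Lemma \ref{lem:distance}, applied to $a+\hat a$,
shows that they agree on $e^0_w$. The operator $ZZ$ on $w$ commutes with all
the measurements, and (a) follows.

The minimization is done by dynamic programming from the leaves. For each edge
and each value of its label, compute the least number of nonzero labels below
it. The checks at a vertex involve $\poly(J)$ bits, so each table entry is a
minimum of $2^{\poly(J)}$ sums. There are $R$ stages, and $\mathcal T_w$ has
$2^{\poly(J)}$ edges. This gives the stated size and depth.

For (b), take the product of $XX$ over the pairs in the support of $\sigma_w$.
By Lemma \ref{lem:extension}, every measured parity vanishes when $\sigma_w$ is
placed on both the tails and the heads. The product therefore commutes with
these parities and keeps its value $(-1)^{\langle\sigma_w,b\rangle}$. It equals
$XX$ on $w$ times $X$ operators on auxiliary qubits, whose values are measured.
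Apply $Z$ to the head of $w$ if these values multiply to $-1$. The remaining
$Z$ error is $\langle\sigma_w,b\rangle$, which proves (b).
\end{IEEEproof}

\begin{IEEEproof} (of Theorem \ref{thm:purify})
Put $J_1=\lceil\log\theta\rceil+1$ and
$J_2=\lceil\log(\theta M_{J_1})\rceil+1$, and let $K=K_{J_2}$. Both $J_1$ and
$J_2$ are $\polylog\theta$. Exchanging the roles of $X$ and $Z$ in Lemma
\ref{lem:onesided} gives a protocol that removes $Z$ errors. Use this protocol,
with $J=J_2$, as a second stage for $g_1,\ldots,g_K$.

The second stage needs $K\polylog\theta$ input families. Divide them into
groups of $K_{J_1}\le K$, and produce each group by a first stage, namely Lemma
\ref{lem:onesided} with $J=J_1$. Surplus outputs of the last group are measured
and ignored. The Pauli corrections of the first stage need not be applied. They
flip known parities of the later outcomes and corrections, which is accounted
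for classically. The two stages thus form a single site circuit $\Gamma$.

Let $N(w)$ be the union of the sets $N_{J_1}(w')$ over $w'\in N_{J_2}(w)$.
Suppose that at most $\theta$ of its pairs have an error. By (a), no pair in
$N_{J_2}(w)$ has an $X$ error. By (b), at most $\theta M_{J_1}\le2^{J_2-1}$ of
them have a $Z$ error. The exchanged form of (a) now shows that $w$ has no $Z$
error. The exchanged form of (b) shows that it has no $X$ error.
\end{IEEEproof}

\section{Computation with Sparse Faults}\label{sec:sparse}

We now let every quantum operation be faulty, provided that the faults are
locally sparse.

\begin{thm}\label{thm:sparse}
There is a constant $c_2$ for which the following holds. Every source circuit
of width $W\ge2^{(\log 2t)^{c_2}}$ and depth $D$ is simulated by a physical
circuit of width $W\polylog t$ and depth $D\polylog t$. The physical circuit
has a list of at most $WD\polylog t$ sets of locations, called \emph{regions},
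each of size $2^{\polylog t}$. If every region contains at most $t$ faults,
then the output distribution is exactly that of the source circuit.
\end{thm}

\begin{IEEEproof}
Take $K$ and $\Gamma$ from Theorem \ref{thm:purify} with $\theta=4t^4$. Then
$k$ divides $K$. Let $P=P_0\cup P_1$, where $P_0$ and $P_1$ each contain
$m=\lceil(W+8k)/K\rceil$ sites. Each site holds $K$ logical qubits in $K/k$
blocks. The $i$th logical qubits of all the sites form \emph{lane} $i$.

The source qubits reside in $P_0$, and the remaining logical qubits are
dummies. Every block, including the initial blocks $\ket{\bar0}$, comes from a
factory. The assumption on $W$ gives $m\ge L$, so rounding up to whole
factories costs only a constant factor.

Blocks are moved by teleportation, as in \cite{Knill}. We apply a transversal
$\CNOT$ between a data block and a block of encoded Bell halves, measure both,
and decode. Logical Pauli corrections are applied to the receiving blocks as
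physical Pauli gates.

\emph{1) Permutations within lanes.} Suppose that lane $i$ is to be permuted by
$g_i$. Define a \emph{site state} as follows. Take one local Bell pair for each
input qubit of $\Gamma$, and call one half of it a \emph{port}. Apply the
unitary part of $\Gamma$ to the other halves. Then encode four sets of qubits
in separate blocks, padded with $\ket0$: the tail outputs, the head outputs,
the qubits to be measured in the $Z$ basis, and those to be measured in the $X$
basis. The ports are left unencoded.

This is a CSS state of width $K\polylog t$ and preparation depth $\polylog t$.
It is the same for all sites, so factories can supply it.

For each raw pair required by Theorem \ref{thm:purify}, make a Bell measurement
on the two corresponding ports. This is a fusion in the sense of \cite{Fusion}.
It commutes with $\Gamma$ and with the encoders, which act on other qubits. It
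therefore has the same effect as supplying $\Gamma$ with that raw pair, up to a
known Pauli operator that is accounted for classically. An error on either
port, or a fault in the Bell measurement, becomes an error on that one raw
pair.

Measure and decode the blocks that $\Gamma$ measures. Theorem \ref{thm:purify}
now gives encoded Bell pairs along $g_1,\ldots,g_K$. Teleport the data through
them.

\emph{2) Arbitrary permutations.} A fixed permutation of the lanes can be
applied at every site of $P_1$ by teleportation through identical CSS states.
We combine this operation with step 1 to permute the $mK$ logical qubits of
$P_0$ arbitrarily.

Join the present lane of each of these qubits to its target lane. This gives an
$m$-regular bipartite multigraph, which splits into $m$ permutations of $[K]$.
Route each of them through a Bene\v{s} network \cite{Benes} with $2\log K-1$
stages. In each stage, a qubit either keeps its lane or flips one bit of the
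lane index, and this bit depends only on the stage. Every lane always holds
exactly $m$ of the qubits.

To carry out a stage, use step 1 to put the qubits that must flip in $P_1$, and
the others in $P_0$. Then flip the bit at every site of $P_1$. A last use of
step 1 sends every qubit to its target site. The total depth is $\polylog t$,
because $\log K=\polylog t$.

\emph{3) Gates.} Consider one layer of the source circuit. Add operations on at
most $8k$ dummies, so that the number of operations of each kind other than
controlled $X$ is a multiple of $k$. Dummies interact only with each other.
Permute the qubits so that each block has a single role and the operands of
each gate are aligned.

A measurement with reset is done by measuring the block, decoding, and
replacing it with a fresh block $\ket{\bar0}$. The gates $S$, $\CNOT$ and
$\CCZ$ are given by Lemma \ref{lem:code}(c). For $H$, apply $\CZ$ between the
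block and a fresh block whose logical qubits are in $\ket+$. Measure the old
block in the $X$ basis, and apply the resulting logical $X$ corrections to the
new one. A controlled $X$ is a logical Pauli gate. Finally, undo the
permutation.

\emph{4) Faults.} There are three kinds of region:
\begin{itemize}
\item the locations of one factory;
\item the locations that act on one block after it leaves its factory;
\item for one output pair $w$ in one use of step 1, the locations of all
factories that supply a port of a pair in $N(w)$, together with all later
locations on those ports.
\end{itemize}
A block is in use for only $\polylog t$ steps. The regions therefore have size
$2^{\polylog t}$, and there are at most $WD\polylog t$ of them. Assume that
each contains at most $t$ faults.

We show by induction over the operations that the state is the intended
encoded state, with errors on at most $8t$ symbols of each block. A block has
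at most $t$ bad symbols when it leaves its factory, and faults in its own
region add at most $t$ more. Before it is measured or teleported, it takes part
in at most one transversal gate of step 3. That gate involves at most three
blocks and does not mix positions, so it leaves at most $6t$ bad symbols. The
other block in a teleportation contributes at most $2t$. Hence every measured
block has at most $8t$ bad symbols, and it is decoded correctly by Lemma
\ref{lem:code}(b).

It remains to check the hypothesis of Theorem \ref{thm:purify}. By Lemma
\ref{lem:factory}, a factory with $f$ faults has errors on at most $fL$ output
qubits. A later fault on a port affects one raw pair. Thus at most
$tL\le\theta$ pairs in $N(w)$ have an error, and every output pair is correct.
This completes the induction.

By the second principle of Section \ref{sec:noise}, each measurement of the
source circuit has its ideal distribution, conditioned on everything before it.
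\end{IEEEproof}

\section{The General Case: Constant Noise and Constant Space}\label{sec:general}

\begin{thm}\label{thm:main}
There are constants $p_0,c>0$ for which the following holds. Consider a source
circuit of width $W$ and depth $D$, and let $0<\varepsilon\le1/2$. Put
\[
\lambda=2+\log\log\frac{WD}{\varepsilon},
\]
and suppose that $W\ge2^{\lambda^c}$. Then there is a physical circuit of width
$O(W)$ and depth at most $D\lambda^c$ whose output, under any local stochastic
noise of rate $p\le p_0$, is within total variation distance $\varepsilon$ of
the output of the source circuit. It uses $\poly(W)$ classical gates per step
beyond those of the source circuit, and it can be constructed in polynomial
time.
\end{thm}

\begin{rem}
As in \cite{GottesmanConstant,FGL,TKY}, idle qubits are kept in a constant-rate
memory, and only a small fraction of the qubits are processed at one time.
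Here that fraction is $1/\poly(\lambda)$.
\end{rem}

For the memory we use quantum Tanner codes \cite{LZ}, with the following
result of Gu \emph{et al.} \cite{Gu}. There are constants $\gamma,\beta>0$ and
a family of CSS codes, with lengths $n$ within a constant factor of any large
target, that have $\Omega(n)$ logical qubits and distance greater than
$2\gamma n$. Each check has bounded weight, and each qubit lies in a bounded
number of checks. Suppose that an $X$ error has weight $e$ modulo stabilizers,
that $f$ syndrome bits are wrong, and that $e+f\le\gamma n$. Then $r$
iterations of a parallel decoder, each of constant depth, leave an error of
weight at most $2^{-\Omega(r)}e+\beta f$ modulo stabilizers. The same holds for
$Z$ errors.

\begin{IEEEproof} (of Theorem \ref{thm:main})
Let $t$ be the least power of two that is at least $2\log(WD/\varepsilon)$ and
at least a sufficiently large absolute constant. Then $\log t=O(\lambda)$.
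Choose a memory code of length $n=\Theta(t)$, with $n\ge16t/\gamma$ and with at
least $k$ logical qubits. We use $k'$ of its logical qubits, where $k'$ is the
largest available multiple of $k$, and leave the others in $\ket0$. The source
qubits then occupy $O(W/n)$ memory blocks.

\emph{1) The memory.} Each memory block undergoes repeated rounds of syndrome
measurement, decoding and correction. With a suitable constant number of
decoder iterations, a round has constant depth and halves the old error. Each
fault in a round causes $O(1)$ data and syndrome errors. Hence there is a
constant $\gamma'>0$ such that a round with at most $\gamma'n$ faults preserves
the bound $\gamma n/4$ on the weights of the $X$ and $Z$ errors, modulo
stabilizers.

Suppose that two blocks satisfy this bound and undergo a transversal Bell
measurement with at most $\gamma'n$ faults. For small enough $\gamma'$, the
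outcomes have errors of weight at most $\gamma n$ modulo stabilizers. Their
syndromes can be computed exactly, so $O(\log n)$ decoder iterations recover
the logical outcomes.

\emph{2) Transfers.} A \emph{transfer state} consists of $k'$ encoded Bell
pairs. One half of them is in a memory block, and the other half is in $k'/k$
blocks of Lemma \ref{lem:code}. This is a CSS state. We check that it can be
prepared in width $t\polylog t$ and depth $\polylog t$. Only the memory encoder
needs comment.

Let $C_0\subseteq C_1$ be the space of $X$ stabilizers and the kernel of the
$Z$ checks. Choose an information set $I_0$ of $C_0$, and extend it to an
information set $I_0\cup I_1$ of $C_1$. Place the logical qubits on $I_1$, the
state $\ket0$ on $I_0$, and the state $\ket+$ elsewhere. Now measure the $Z$
checks. For each value $x$ on $I_1$, exactly one string survives. It is
$c(x)+y$, where $c(x)\in C_1$ equals $x$ on $I_1$ and $0$ on $I_0$, and $y$ is
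a linear function of the outcomes. Apply $X^y$. Measuring the $X$ checks then
gives
\[
\sum_{c_0\in C_0}(-1)^{\langle y',c_0\rangle}\ket{c(x)+c_0},
\]
where $y'$ is supported on $I_0$ and is a linear function of the outcomes.
Applying $Z^{y'}$ completes the encoding.

A circuit called the \emph{processor} makes transfer states in factories. To
\emph{load} a stored block, it releases the memory half of a transfer state,
and the stored block is teleported through it. To \emph{store} data, the
processor teleports them into the memory half, applies the Pauli corrections,
and releases that half. Releases are timed to coincide with the end of a memory
round. Both operations take $\polylog t$ steps of the processor.

\emph{3) The schedule.} Divide the memory blocks into $G$ groups of nearly
equal size. Each source operation involves at most three groups. A source layer
therefore splits into at most $G^3$ sublayers, each involving at most three
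groups. For each sublayer, the processor loads these groups, simulates the
sublayer as in Theorem \ref{thm:sparse}, stores the groups, and discards its
dummies. The memory is initialized, one group at a time, by storing blocks
$\ket{\bar0}$.

The processor has width $(W/G)\polylog t+2^{\polylog t}$ and depth
$DG^3\polylog t$. Its regions are those of Theorem \ref{thm:sparse}, together
with the factories and blocks used in transfers. They all have size at most
some $M=2^{\polylog t}$ that does not depend on $G$.

Implement the processor by Lemma \ref{lem:reduction} with $\eta=1/(2M)$. This
multiplies its width and depth by a factor $\polylog t$ that does not depend on
$G$. We can therefore choose $G=\polylog t$ so that the width becomes
$O(W)+2^{\polylog t}$. For large enough $c$, this is $O(W)$, and the depth is
at most $D\lambda^c$. The memory runs directly on the physical qubits and also
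has width $O(W)$.

\emph{4) The probability of failure.} Call the fault set \emph{good} if the
following conditions hold.
\begin{itemize}
\item Every region of the processor contains at most $t$ of the faults that
remain after Lemma \ref{lem:reduction} is applied.
\item Every released memory block has at most $\gamma n/8$ additional faults.
\item Every memory round, and every Bell measurement on memory blocks, has at
most $\gamma'n$ faults.
\end{itemize}
By (\ref{eq:union}), a region violates the first condition with probability at
most $(M\eta)^{t+1}\le2^{-t}$. Each instance of the other two conditions fails
with probability at most $2^{O(n)}(O(p))^{\Omega(n)}$. This is at most $2^{-t}$
if $p_0$ is small enough. There are $WD\polylog t$ instances in all. Since
$2^{-t/2}\le\varepsilon/(WD)$, the fault set is good except with probability
\[
WD\,2^{-t}\polylog t\le\varepsilon\,2^{-t/2}\polylog t\le\varepsilon .
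\]

Fix a good fault set. A released memory block has errors on at most
$2t+\gamma n/8\le\gamma n/4$ qubits. By part 1, every memory block keeps this
bound modulo stabilizers, and every load is decoded correctly. Inside the
processor, the induction in the proof of Theorem \ref{thm:sparse} applies
without change. The output therefore has exactly the ideal distribution.

The classical control uses $W2^{\polylog t}=\poly(W)$ gates per step. The
graphs, codes and tables in the construction can be computed in time
$2^{\polylog t}\le\poly(W)$. What remains is composing permutations, finding
matchings and linear algebra, all of which take polynomial time.
\end{IEEEproof}

\section{Consequences}\label{sec:consequences}

The width condition in Theorem \ref{thm:main} is somewhat stronger than that of
\cite{HL}, which is $W\ge2^{O(\lambda\log\lambda)}$. Both hold for large $W$
whenever $D/\varepsilon$ is at most quasi-polynomial in $W$. In particular, we
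have the following.

\begin{cor}
Source circuits of width $W$ and depth $\poly(W)$ can be simulated, below a
constant noise threshold and with inverse-polynomial error, with constant space
overhead and time overhead $(\log\log W)^{O(1)}$.
\end{cor}

This is smaller than every positive power of $\log W$, so the conjecture of
\cite{NP} is false. The same bound holds for the product of the space and time
overheads.

Theorem \ref{thm:sparse} also applies to worst-case faults.

\begin{cor}
Source circuits of width at least $2^{(\log 2t)^{c_2}}$ can be protected
against any $t$ adversarial faults with space and time overhead $\polylog t$.
\end{cor}

These results are consistent with the known lower bounds. Bharti \emph{et al.}
\cite{BHT} show that storing $W$ qubits for $D$ steps requires
$\Omega(D(W+\log(D/\varepsilon)))$ locations. At the widths considered here,
this is only a constant overhead. The classical $\Omega(N\log N)$ bounds
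\cite{PST,GG} arise from reading unencoded inputs with noisy gates, whereas
classical inputs are read without noise in the present model.

\section{Conclusion}

Arbitrary connectivity does not force a logarithmic overhead in fault-tolerant
quantum computation. A logical qubit must cross logarithmically wide cuts, but
the wires in those cuts can be shared among qubits that have different sources
and different destinations.

We have not optimized the exponent $c$, and the construction is not intended
for circuits of practical size. It remains open whether wide circuits admit
constant overhead in space and time together, or whether some power of
$\log\log N$ is necessary. It would also be of interest to remove the
assumption that classical control is noiseless.

\appendix[Proof of Lemma \ref{lem:reduction}]

We use level reduction in the following form
\cite{AGP,Aliferis,GottesmanIntro}. Let $\mathcal C^+$ be obtained from a
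physical circuit $\mathcal C$ by encoding each qubit in the seven-qubit code,
and replacing each location by a fault-tolerant gadget with error correction.
There is a constant $b\ge1$ such that the width and depth grow by at most a
factor $b$, and each location $\ell$ of $\mathcal C$ has an \emph{extended
rectangle} of at most $b$ locations of $\mathcal C^+$.

Every fault set $F$ of $\mathcal C^+$ determines a set $F^-$ of locations of
$\mathcal C$. Each $\ell\in F^-$ has two faults of $F$ in its extended
rectangle. Because overlapping rectangles are truncated, these pairs can be
chosen to be disjoint. The circuit $\mathcal C^+$ with faults at $F$, followed
by ideal decoders on its outputs, is equivalent to $\mathcal C$ with faults at
$F^-$. The syndromes become part of the environment. The equivalence is
obtained one rectangle at a time, for all values of the classical control bits,
so it also holds inside a surrounding circuit.

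We add to $\mathcal C^+$ a unitary decoding circuit on each block that is about
to be released. It has constant size, which we may take to be at most $b$, and
it lies in no extended rectangle. Without faults, it is the ideal decoder. With
faults, it is the ideal decoder followed by some operation on the released
qubit and the environment. This operation is an additional fault on that qubit.

Put $\mathcal C_0=\mathcal C$ and $\mathcal C_{i+1}=\mathcal C_i^+$, decoders
included, and let $\mathcal C'=\mathcal C_h$. Let $F_h$ be its fault set, and
put $F_{i-1}=F_i^-$. Unfolding the pairs assigns to each location of $F_i$ a
\emph{witness}, which is a set of $2^{h-i}$ locations of $F_h$. For a fixed
location of $\mathcal C_i$, the sum of $p^{2^{h-i}}$ over its possible
witnesses is at most $q_i$, where $q_h=p$ and $q_{i-1}=b^2q_i^2$.

Distinct locations of $F_0$ have disjoint witnesses. A union bound over the
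witnesses therefore shows that $F_0$ is local stochastic with rate $q_0$. Take
$p_1=1/(2b^2)$. Then $q_0\le2^{-2^h}$, which is at most $\eta$ for
$h=\lceil\log\log(1/\eta)\rceil$. The overhead is
$O(b)^h=\polylog(1/\eta)$.

A released qubit suffers an additional fault only if, for some $i\ge1$, the
decoder added for it in $\mathcal C_i$ contains a location of $F_i$. Such a
location lies in no extended rectangle, so it is not used in any other witness.
Distinct released qubits thus have disjoint witnesses. The set of those with an
additional fault is local stochastic with rate
$b\sum_{i=1}^hq_i\le2bp$. \hfill\IEEEQED

\begin{thebibliography}{99}

\bibitem{vonNeumann}
J.~von Neumann, ``Probabilistic logics and the synthesis of reliable organisms
from unreliable components,'' in \emph{Automata Studies}. Princeton Univ.
Press, 1956, pp. 43--98.

\bibitem{AB}
D.~Aharonov and M.~Ben-Or, ``Fault-tolerant quantum computation with constant
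error rate,'' \emph{SIAM J. Comput.}, vol.~38, no.~4, 2008.

\bibitem{KLZ}
E.~Knill, R.~Laflamme, and W.~H. Zurek, ``Resilient quantum computation,''
\emph{Science}, vol.~279, 1998.

\bibitem{GottesmanConstant}
D.~Gottesman, ``Fault-tolerant quantum computation with constant overhead,''
\emph{Quantum Inf. Comput.}, vol.~14, 2014.

\bibitem{FGL}
O.~Fawzi, A.~Grospellier, and A.~Leverrier, ``Constant overhead quantum
fault-tolerance with quantum expander codes,'' in \emph{Proc. FOCS}, 2018.

\bibitem{YK}
H.~Yamasaki and M.~Koashi, ``Time-efficient constant-space-overhead
fault-tolerant quantum computation,'' \emph{Nature Phys.}, vol.~20, 2024.

\bibitem{TKY}
S.~Tamiya, M.~Koashi, and H.~Yamasaki, ``Polylog-time- and
constant-space-overhead fault-tolerant quantum computation with quantum
low-density parity-check codes,'' arXiv:2411.03683, 2024.

\bibitem{NP}
Q.~T. Nguyen and C.~A. Pattison, ``Quantum fault tolerance with constant-space
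and logarithmic-time overheads,'' in \emph{Proc. STOC}, 2025, arXiv:2411.03632.

\bibitem{HL}
Z.~Han and Z.-W. Liu, ``Purely-logarithmic-time- and constant-space-overhead
fault-tolerant quantum computation,'' arXiv:2609.28461, 2026.

\bibitem{KL}
E.~Knill and R.~Laflamme, ``Theory of quantum error-correcting codes,''
\emph{Phys. Rev. A}, vol.~55, 1997.

\bibitem{KT}
A.~Krishna and J.-P. Tillich, ``Towards low overhead magic state
distillation,'' \emph{Phys. Rev. Lett.}, vol.~123, 2019.

\bibitem{LCH}
S.-J. Lin, W.-H. Chung, and Y.~S. Han, ``Novel polynomial basis and its
application to Reed--Solomon erasure codes,'' in \emph{Proc. FOCS}, 2014.

\bibitem{BGH}
A.~Borodin, J.~von zur Gathen, and J.~Hopcroft, ``Fast parallel matrix and GCD
computations,'' \emph{Inf. Control}, vol.~52, 1982.

\bibitem{Mulmuley}
K.~Mulmuley, ``A fast parallel algorithm to compute the rank of a matrix over
an arbitrary field,'' \emph{Combinatorica}, vol.~7, 1987.

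\bibitem{LZB}
C.-Y. Lai, Y.-C. Zheng, and T.~A. Brun, ``Fault-tolerant preparation of
stabilizer states for quantum CSS codes by classical error-correcting codes,''
arXiv:1605.05647, 2016.

\bibitem{ZLB}
Y.-C. Zheng, C.-Y. Lai, and T.~A. Brun, ``Efficient preparation of large block
code ancilla states for fault-tolerant quantum computation,'' arXiv:1710.00389,
2017.

\bibitem{Batcher}
K.~E. Batcher, ``Sorting networks and their applications,'' in \emph{Proc.
AFIPS Spring Joint Comput. Conf.}, 1968.

\bibitem{HK}
D.~Harley and R.~Koenig, ``Fault-tolerant one-shot entanglement generation with
constant-sized quantum devices in the plane,'' arXiv:2604.05870, 2026.

\bibitem{BDSW}
C.~H. Bennett, D.~P. DiVincenzo, J.~A. Smolin, and W.~K. Wootters,
``Mixed-state entanglement and quantum error correction,'' \emph{Phys. Rev. A},
vol.~54, 1996.

\bibitem{PY}
M.~Parter and E.~Yogev, ``Low congestion cycle covers and their
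applications,'' in \emph{Proc. SODA}, 2019.

\bibitem{Tanner}
R.~M. Tanner, ``A recursive approach to low complexity codes,'' \emph{IEEE
Trans. Inf. Theory}, vol.~27, no.~5, 1981.

\bibitem{LU}
F.~Lazebnik and V.~A. Ustimenko, ``Explicit construction of graphs with an
arbitrary large girth and of large size,'' \emph{Discrete Appl. Math.},
vol.~60, 1995.

\bibitem{Knill}
E.~Knill, ``Quantum computing with realistically noisy devices,''
\emph{Nature}, vol.~434, 2005.

\bibitem{Fusion}
S.~Bartolucci \emph{et al.}, ``Fusion-based quantum computation,''
\emph{Nature Commun.}, vol.~14, 2023.

\bibitem{Benes}
V.~E. Bene\v{s}, \emph{Mathematical Theory of Connecting Networks and Telephone
Traffic}. Academic Press, 1965.

\bibitem{LZ}
A.~Leverrier and G.~Z\'emor, ``Quantum Tanner codes,'' in \emph{Proc. FOCS},
2022.

\bibitem{Gu}
S.~Gu, E.~Tang, L.~Caha, S.~H. Choe, Z.~He, and A.~Kubica, ``Single-shot
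decoding of good quantum LDPC codes,'' \emph{Commun. Math. Phys.}, vol.~405,
2024, arXiv:2306.12470.

\bibitem{BHT}
K.~Bharti, T.~Haug, and A.~Tanggara, ``Fault-tolerant quantum computation
cannot be achieved with constant spacetime overhead,'' arXiv:2608.26272, 2026.

\bibitem{PST}
N.~Pippenger, G.~D. Stamoulis, and J.~N. Tsitsiklis, ``On a lower bound for the
redundancy of reliable networks with noisy gates,'' \emph{IEEE Trans. Inf.
Theory}, vol.~37, no.~3, 1991.

\bibitem{GG}
P.~G\'acs and A.~G\'al, ``Lower bounds for the complexity of reliable Boolean
circuits with noisy gates,'' \emph{IEEE Trans. Inf. Theory}, vol.~40, no.~2,
1994.

\bibitem{AGP}
P.~Aliferis, D.~Gottesman, and J.~Preskill, ``Quantum accuracy threshold for
concatenated distance-3 codes,'' \emph{Quantum Inf. Comput.}, vol.~6, 2006.

\bibitem{Aliferis}
P.~Aliferis, ``Level reduction and the quantum threshold theorem,'' Ph.D.
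dissertation, California Institute of Technology, 2007, arXiv:quant-ph/0703230.

\bibitem{GottesmanIntro}
D.~Gottesman, ``An introduction to quantum error correction and fault-tolerant
quantum computation,'' arXiv:0904.2557, 2009.

\end{thebibliography}

\end{document}
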